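\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Rand}{Rand}
\DeclareMathOperator{\cov}{cover}
\DeclareMathOperator{\vol}{vol}
\newcommand{\El}{\mathcal{E}}
\newcommand{\Ball}{\mathbb{B}}

\title{An Algorithm for Sorting with Arbitrary Prices\\ that is Universally Optimal up to a Polylog Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In sorting with priced information, every pair of $n$ keys has its own comparison cost, and some pairs cannot be compared at all. We consider the general form of the problem, in which nothing is promised about the keys and the outcome of every allowed comparison must be determined. Its complexity has been known only for special cost structures. Even the unit-cost case, the acyclic orientation game of Aigner, Triesch and Tuza, has been open for general graphs.

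We determine the complexity of \emph{every} cost structure up to a polylogarithmic factor. Let $C$ be the maximum, over all orders of the keys, of the cost of the cheapest proof. Every algorithm pays at least $C$ on some input. We give a deterministic polynomial-time algorithm, FrontierSort, that never pays more than $O(C\log^3 n)$. It is therefore within a factor $O(\log^3 n)$ of any algorithm, even a randomized one designed for the given costs.

With randomization the bound drops to $O(C\log n)$, which is tight. The optimal cost itself is NP-hard to approximate within $n^{1-\varepsilon}$, which essentially closes a gap left open by Pikhurko.
\end{abstract}

\section{Introduction and main results}

Charikar, Fagin, Guruswami, Kleinberg, Raghavan and Sahai~\cite{cfgkrs} proposed to study computation in which each piece of the input has a price, and to measure a query strategy against the cheapest proof of its answer. They singled out sorting with non-uniform comparison costs as a hard case. Progress has come mostly one cost structure at a time. For instance, Goswami and Jacob~\cite{gj-bi} gave an $O(\log^3 n)$-competitive randomized algorithm for the bichromatic costs suggested in~\cite{cfgkrs}. They asked for a deterministic algorithm, and for richer cost structures with polylogarithmic guarantees.

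In a companion paper~\cite{gj-dag} the same authors formulate the general problem, \emph{DAG sorting with arbitrary costs}. The input is a graph $G=(V,E)$ on $n\ge2$ keys with a rational cost $c_e\ge 0$ on each edge. Non-edges are the comparisons of infinite cost. The keys have a hidden linear order $\prec$. Comparing the endpoints of an edge $e$ costs $c_e$ and reveals which is smaller. The task is to determine the direction of every edge, by comparison or by transitivity. If the keys can be sorted with the allowed comparisons, this is the same as sorting them.

A linear order $\sigma$ of $V$ turns $G$ into a DAG $G_\sigma$, with arcs pointing from smaller to larger keys. An arc $(u,v)$ is \emph{essential} if it is the only directed path from $u$ to $v$. The essential arcs imply all the others. Reversing one essential arc creates no cycle, so a correct algorithm must compare each of them. They are thus the cheapest proof, and we write $H_\sigma$ for their total cost. For a sortable instance, $H_\sigma$ is the cost of the Hamiltonian path. Define
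\[
 C(G)=\max_{\sigma} H_\sigma ,
\]
where the costs are regarded as part of $G$. Let $\Det(G)$ be the least worst-case cost of a deterministic algorithm that is designed for $G$ and has unlimited running time. Let $\Rand(G)$ be the least worst-case expected cost of such a Las Vegas algorithm. Then
\[
 C(G)\le \Rand(G)\le \Det(G).
\]
These quantities depend delicately on $G$. With unit costs, $C(K_n)=n-1$, whereas the subgraph $K_{n/2,n/2}$ has $C=n^2/4$.

No algorithm can stay close to $H_\prec$ on every instance: already on $K_{n/2,n/2}$ the ratio is $\Omega(n)$~\cite{gj-dag}. One can still ask for \emph{universal optimality}~\cite{hhrtt}, that is, for one algorithm that does about as well on each $G$ as the best algorithm for that $G$. This leads to the question we study: \textit{What is the cost of sorting under a given cost structure, and can a single efficient algorithm attain it for all cost structures?}

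\subsection{Related Work}

For unit costs, $\Det(G)$ is the value of the \emph{acyclic orientation game} of Aigner, Triesch and Tuza~\cite{att}. Alon and Tuza~\cite{at} proved that it is $O(n\log^3 n)$ for random graphs. Pikhurko~\cite{pik} proved the general bound $(1/4+o(1))n^2$. Banerjee and Richards~\cite{br} gave a bound of $O((n+q)\log n)$ when $q$ pairs are forbidden, and Manas~\cite{manas} gave $O(n\alpha(G)\log n)$, where $\alpha$ is the independence number. The best guarantee relative to $\Det(G)$ that we know for all graphs is also Pikhurko's: comparing every edge loses a factor $O(n/\log n)$. He showed that approximating $\Det(G)$ within $74/73-\varepsilon$ is NP-hard, and posed the problem of closing the gap between these two factors.

Goswami and Jacob~\cite{gj-dag} gave an $O(\log^3 n)$-instance-optimal algorithm for complete bipartite graphs, with respect to a neighborhood of the instance. For general graphs with unit costs they obtained $\widetilde O(\min(wn^{1.5},n^2))$ comparisons for DAGs of width $w$, and left polylogarithmic guarantees open. Competitive ratios for structured costs were studied by Gupta and Kumar~\cite{gk}. When all costs are finite, $C(G)$ is the cost of the heaviest Hamiltonian path, and the AKS network~\cite{aks} pays $O(C(G)\log n)$ because each of its layers is a matching. The difficulty in our setting comes from forbidden pairs and their interaction with the costs.

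\noindent\textit{Generalized sorting:} Here the costs are unit and $G_\prec$ is promised to contain a Hamiltonian path. The bound $\widetilde O(n^{1.5})$ of Huang, Kannan and Khanna~\cite{hkk} was recently lowered to $\widetilde O(n^{4/3})$ by Behnezhad and Ferrante~\cite{bf}, to $O(n\log^4 n)$ by Khanna, Putterman and Song~\cite{kps}, and to $O(n\log n)$ by Daliri and Mackey~\cite{dm}. All these algorithms are randomized. The last two predict the edge directions and then repair the prediction by the method of Lu, Ren, Sun and Zhang~\cite{lrsz}, which relies on the promise.

\noindent\textit{Techniques we build on:} Predicting an order from a central point of the order polytope goes back to Kahn and Linial~\cite{kl}; see also~\cite{hkk,amm}. Our central point comes from the inscribed ellipsoid method of Tarasov, Khachiyan and Erlikh~\cite{tke}, which we extend to several weighted ellipsoids with a common center. We also use the analysis of greedy set cover~\cite{chvatal}, binary search along a chain decomposition as in~\cite{dkmrv}, and random sampling in the style of Clarkson and Shor~\cite{cs}.

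\subsection{Our Results}

Our main result is that the lower bound $C(G)$ is always nearly attained, and that this needs no randomness.

\begin{restatable}[Universal Optimality of FrontierSort]{theorem}{thmmain}\label{thm:main}
There is a deterministic polynomial-time algorithm FrontierSort and a constant $\gamma$ such that, for every graph $G$ with nonnegative costs and every hidden order, FrontierSort determines the direction of all edges at cost at most $\gamma(\log n)^3\,C(G)$.
\end{restatable}

Thus $C(G)$, $\Rand(G)$ and $\Det(G)$ agree up to a factor $O(\log^3 n)$ for every cost structure. In particular, randomization never saves more than this factor. Any worst-case bound for any class of graphs and costs, including the bounds for the acyclic orientation game listed above, is matched by FrontierSort up to the same factor.

For randomized algorithms a much simpler argument gives the tight factor, together with a bound that depends on the instance. Deal the keys independently and uniformly into $t$ piles. Let $S_\prec(t)$ be the expected sum of the proof costs of the subinstances induced by the piles, and let $S_\prec=\max_{1\le t\le n}S_\prec(t)$.

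\begin{restatable}[Randomized Sorting in Rounds]{theorem}{thmrand}\label{thm:rand}
For every integer $1\le r\le\lceil\log n\rceil$ there is a polynomial-time Las Vegas algorithm that makes its comparisons in $r$ parallel rounds and has expected cost at most $6r\,n^{1/r}S_\prec\le 6r\,n^{1/r}C(G)$. In particular, $\Rand(G)\le 12\lceil\log n\rceil\,C(G)$.
\end{restatable}

The factor $\log n$ is necessary, because $\Rand(K_n)\ge\log n!$. Neither algorithm is told $C(G)$, and neither could estimate it:

\begin{restatable}[Hardness of Approximation]{theorem}{thmhard}\label{thm:hard}
For every $\varepsilon>0$ it is NP-hard to approximate any of $\Det(G)$, $\Rand(G)$ and $C(G)$ within a factor $n^{1-\varepsilon}$, even for unit costs.
\end{restatable}

So the factor $O(n/\log n)$ of~\cite{pik} is essentially the best possible for computing the value of the game, although the game can be \emph{played} almost optimally in polynomial time.

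These theorems do not bound the competitive ratio. The benchmark $C(G)$ ranges over all orders and can be much larger than the cost of the Hamiltonian path of a particular sortable instance. Our results are therefore incomparable with those of~\cite{gj-bi} and~\cite{dm}, which give stronger guarantees in their restricted settings.

\noindent\textbf{Future Directions:} We do not know whether $\Det(G)=O(C(G)\log n)$. For unit costs, the logarithm of the number of acyclic orientations is a second lower bound. It would be interesting to know whether the larger of the two lower bounds determines $\Rand(G)$ up to a constant factor.

\noindent\textbf{Roadmap:} Section~\ref{sec:def} defines FrontierSort. Section~\ref{sec:structure} outlines the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:detail} carries it out. Theorems~\ref{thm:rand} and~\ref{thm:hard} are proved in Appendices~\ref{app:rand} and~\ref{app:hard}, and two deferred lemmas in Appendix~\ref{app:omitted}. Throughout, $\log$ is to base $2$.

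\section{FrontierSort: Definition}\label{sec:def}

The control flow of FrontierSort is that of Mergesort. It splits a set $U$ of keys into halves $A$ and $B$, determines all edges inside each half recursively, and then determines the edges between the halves. The halves are only partially ordered, so the merge is where the work lies. During a merge the algorithm maintains a \emph{prediction} of the order. It always compares the edge that would settle the most edges per unit of cost if the prediction were right.

We fix one merge and put $N=|U|\ge2$.

\begin{definition}[Knowledge, cross edges, open edges]
The \emph{knowledge} $P$ is the partial order on $U$ generated by the outcomes of all comparisons made so far inside $U$. An edge is \emph{open} if its endpoints are incomparable in $P$, and \emph{settled} otherwise. A \emph{cross edge} is an edge $ab$ with $a\in A$ and $b\in B$; we always write the endpoint in $A$ first. It \emph{rises} in a linear order $\sigma$ if $a$ precedes $b$, and \emph{falls} otherwise.
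\end{definition}

When the merge starts, only cross edges are open. Let $\le_A$ and $\le_B$ be the reflexive reachability orders of the DAGs $G_\prec[A]$ and $G_\prec[B]$. They are contained in $P$, and they stay fixed during the merge.

\begin{definition}[Domination, cover]
For cross edges $f=a'b'$ and $e=ab$, write $f\sqsubseteq e$ if $a\le_A a'$ and $b'\le_B b$. This is a partial order on the cross edges. Let $\sigma$ be a linear extension of $P$ and let $f$ be open. If $f$ rises in $\sigma$, then $\cov_\sigma(f)$ is the set of open edges $e$ with $f\sqsubseteq e$. If $f$ falls in $\sigma$, it is the set of open edges $e$ with $e\sqsubseteq f$.
\end{definition}

\begin{lemma}\label{lem:dom}
Let $f\sqsubseteq e$. If $P$ says that $f$ rises, it says that $e$ rises. If $P$ says that $e$ falls, it says that $f$ falls. Hence a comparison of an open edge $f$ whose outcome agrees with $\sigma$ settles all of $\cov_\sigma(f)$.
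\end{lemma}
\begin{proof}
Let $f=a'b'$ and $e=ab$. In the first case $a\le_A a'<_P b'\le_B b$. In the second case $b'\le_B b<_P a\le_A a'$.
\end{proof}

\subsection{Cost classes and thinning}\label{sec:thin}

If there is no cross edge, the merge has nothing to do. Otherwise let $c_{\max}$ be the largest cost of a cross edge. A cross edge is \emph{cheap} if it costs at most $c_{\max}/N^2$. The merge begins by comparing all cheap edges, and it ends there if $c_{\max}=0$. The other cross edges fall into $k=\lceil 2\log N\rceil$ classes $E_0,\dots,E_{k-1}$, where $E_i$ contains those with
\[
 \tau_i/2<c_e\le\tau_i,\qquad \tau_i=2^{-i}c_{\max}.
\]

The next step, \emph{thinning}, confines the open edges of each class to a small set of keys. For class $i$, start with $A_i=\emptyset$ and treat the keys $z\in B$ one after another:
\begin{enumerate}
\item Let $T_z=\{a\in A\setminus A_i : az\in E_i\}$.
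\item Find a largest antichain $I_z$ of $(T_z,\le_A)$ and a partition of $T_z$ into $|I_z|$ chains. The partition exists by Dilworth's theorem, and both can be computed by bipartite matching.
\item Locate $z$ in each chain by binary search. This settles all edges between $z$ and $T_z$.
\item Add $I_z$ to $A_i$.
\end{enumerate}
Repeat this with the roles of $A$ and $B$ exchanged to obtain $B_i\subseteq B$, and put $W_i=A_i\cup B_i$. From now on, classes with $W_i=\emptyset$ are ignored.

\subsection{Predictions and how to compute them}\label{sec:pred}

Let $\Ball$ denote the Euclidean unit ball of the appropriate dimension. An \emph{ellipsoid} with center $x$ is a set $x+M\Ball$ with $M$ symmetric and positive definite. Its volume is $\det M\cdot\vol\Ball$. For each class consider the order polytope of the knowledge restricted to $W_i$,
\[
 Q_i(P)=\{y\in[0,1]^{W_i} : y_u\le y_v \text{ for all } u,v\in W_i \text{ with } u<_P v\}.
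\]

\begin{definition}[Placement, potential, prediction]\label{def:placement}
A \emph{placement} for $P$ consists of a point $x\in[0,1]^U$ with $x_u\le x_v$ whenever $u<_P v$, and, for each class $i$, an ellipsoid
\[
 \El_i=x|_{W_i}+M_i\Ball\ \subseteq\ Q_i(P).
\]
Its \emph{value} is $\sum_i\tau_i\ln\det M_i$. The \emph{potential} $\Phi(P)$ is the supremum of the values of all placements. A \emph{prediction} is obtained from a placement of value at least $\Phi(P)-\tau_{k-1}/20$ by ordering the keys by increasing $x_v$, with ties broken according to a linear extension of $P$.
\end{definition}

Every prediction is a linear extension of $P$. Note that each class has its own ellipsoid, but all the centers are restrictions of one point $x$. Finding a placement of large value is a convex program, and Appendix~\ref{app:omitted} proves the following.

\begin{restatable}{lemma}{lemcompute}\label{lem:compute}
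A prediction can be computed in deterministic polynomial time.
\end{restatable}

\subsection{Description of FrontierSort}

Algorithm~\ref{alg:main} puts the pieces together. It is first called with $U=V$.

\begin{algorithm}[ht]
\caption{Algorithm FrontierSort$(U)$}\label{alg:main}
\begin{algorithmic}
\IF{$|U|=1$}
 \STATE return
\ENDIF
\STATE split $U$ into sets $A$ and $B$ whose sizes differ by at most one
\STATE call FrontierSort$(A)$ and FrontierSort$(B)$
\STATE compare all cheap cross edges
\FOR{each cost class $i$}
 \STATE thin the class, obtaining $W_i$ (Section~\ref{sec:thin})
\ENDFOR
\WHILE{there is an open edge}
 \STATE compute a prediction $\sigma$ for the current knowledge (Section~\ref{sec:pred})
 \STATE compare an open edge $f$ that maximizes $|\cov_\sigma(f)|/c_f$
\ENDWHILE
\end{algorithmic}
\end{algorithm}

Edges of cost $0$ are cheap, so the ratios in the loop are well defined. Each iteration settles at least one edge. The algorithm therefore stops after polynomially many steps, with every edge of $G[U]$ settled. A comparison made in the loop is a \emph{confirmation} if its outcome agrees with the current prediction, and a \emph{mistake} otherwise.

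\section{FrontierSort Analysis: Proof Structure}\label{sec:structure}

For $U\subseteq V$ write $C(U)=C(G[U])$. The only property of the benchmark that we need is that it is superadditive on disjoint sets of keys (Lemma~\ref{lem:super}). The merges at one depth of the recursion involve disjoint sets, so Theorem~\ref{thm:main} reduces to the following.

\begin{restatable}[Cost of a merge]{theorem}{thmmerge}\label{thm:merge}
The comparisons made while merging the two halves of a set $U$ of $N$ keys cost $O(C(U)\log^2N)$.
\end{restatable}

The obvious approach is to compare the essential arcs of a predicted order, which cost at most $C(U)$, and to revise the prediction after a mistake. But one mistake can change almost all the essential arcs, so the confirmations that preceded it may be wasted. We need a measure of progress that survives a change of prediction, and we use the number of open edges.

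For this measure to be useful, single confirmations must settle many edges. That is false in general, because an implication may need a long path of unknown arcs. It is true in a merge. We show that every prediction has a \emph{frontier}, a set of cross edges of total cost $O(C(U)\log N)$ such that each open edge follows from \emph{one} of them (Lemmas~\ref{lem:frontier} and~\ref{lem:covering}). The greedy choice then makes the same progress as in set cover, however often the prediction changes.

The second difficulty is that mistakes have different prices. A predictor that makes $O(N\log N)$ mistakes could make all of them on the most expensive edges. Thinning leaves the open edges of cost about $\tau_i$ on only $O(C(U)/\tau_i)$ keys (Lemma~\ref{lem:thin}), so a separate predictor for each class would make affordably few mistakes. The frontier bound, however, needs a single order for all classes. The common center in Definition~\ref{def:placement} provides one, and a mistake in class $i$ still lowers the potential by $\Omega(\tau_i)$ (Lemma~\ref{lem:drop}).

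\paragraph{Putting everything together} Thinning, confirmations and mistakes each cost $O(C(U)\log^2N)$ in one merge. The depth of the recursion contributes the third logarithm.

\section{FrontierSort: Detailed Analysis}\label{sec:detail}

\begin{lemma}[Superadditivity]\label{lem:super}
If $U_1,\dots,U_t$ are disjoint subsets of $U$, then $\sum_j C(U_j)\le C(U)$.
\end{lemma}
\begin{proof}
Let $\sigma_j$ be an order of $U_j$ that attains $C(U_j)$. Order $U$ by listing $U_1$ according to $\sigma_1$, then $U_2$ according to $\sigma_2$, and so on, with the remaining keys at the end. Each $U_j$ is an interval of this order, so a directed path between two of its keys stays inside it. Hence every essential arc of $G_{\sigma_j}[U_j]$ remains essential.
\end{proof}

Applied to the two endpoints of an edge, the lemma gives $c_{\max}\le C(U)$. In the rest of this section we analyze one merge and put $L=\lceil\log N\rceil$.

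\subsection{Thinning Cost Analysis}

\begin{lemma}\label{lem:thin}
After class $i$ has been thinned, every open edge of $E_i$ has both endpoints in $W_i$, and $\tau_i|W_i|\le4C(U)$. Thinning the class costs at most $4L\,C(U)$.
\end{lemma}
\begin{proof}
Let $az\in E_i$, and suppose that $a$ is not in the final set $A_i$. Then $a\in T_z$ when $z$ is treated, so the edge is settled. The same holds on the other side. This proves the first claim.

The sets $I_z$ are pairwise disjoint, because $I_z$ avoids the current $A_i$ and is then added to it. Each $I_z$ is an independent set of $G$, because adjacent keys of $A$ are comparable in $\le_A$. So the sets $\{z\}\cup I_z$, for $z\in B$, are disjoint and induce stars. All edges of a star are essential in any orientation, and here each costs more than $\tau_i/2$. Lemma~\ref{lem:super} gives
\[
 |A_i|\,\tau_i/2=\sum_{z\in B}|I_z|\,\tau_i/2\le C(U).
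\]
The same bound holds for $B_i$, and so $\tau_i|W_i|\le 4C(U)$.

Thinning performs one binary search for each element of $W_i$. Each search is in a chain of fewer than $N$ keys, so it makes at most $L$ comparisons, all of class $i$. The total cost is at most $L\tau_i|W_i|$.
\end{proof}

\subsection{Bounding the cost of the frontier}

\begin{definition}[Frontier]
Let $\sigma$ be a linear extension of $P$. Its \emph{frontier} $F_\sigma$ consists of the $\sqsubseteq$-minimal elements among all cross edges that rise in $\sigma$, together with the $\sqsubseteq$-maximal elements among all cross edges that fall in $\sigma$.
\end{definition}

A frontier edge need not be essential in $G_\sigma[U]$, since it may be implied by a path that crosses between $A$ and $B$ several times. We show that it becomes essential in a suitable induced subgraph.

\begin{lemma}\label{lem:frontier}
The edges of $F_\sigma$ have total cost at most $L\,C(U)$.
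\end{lemma}
\begin{proof}
List $U$ in the order $\sigma$ and halve the list recursively. This gives a binary tree with at most $L$ levels of internal nodes. The endpoints of each edge are separated at exactly one node. For a node with earlier half $Y$ and later half $Y'$, define the disjoint sets
\[
 X^{\uparrow}=(A\cap Y)\cup(B\cap Y'),\qquad X^{\downarrow}=(B\cap Y)\cup(A\cap Y').
\]

Let $e=ab$ be a rising frontier edge separated at this node, so that $a\in A\cap Y$ and $b\in B\cap Y'$. In $X^\uparrow$ all keys of $A$ precede all keys of $B$. A directed path from $a$ to $b$ in $G_\sigma[X^\uparrow]$ therefore runs inside $A$ to some $a'$, takes one rising cross edge $f=a'b'$, and then runs inside $B$ to $b$. Since $\sigma$ extends $P$, it directs the edges inside $A$ and inside $B$ as $\prec$ does. Hence $a\le_A a'$ and $b'\le_B b$, that is, $f\sqsubseteq e$. Minimality of $e$ gives $f=e$, so the path is the arc $e$ itself. Thus $e$ is essential in $G_\sigma[X^\uparrow]$.

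Now let $e=ab$ be a falling frontier edge separated at the node. In the same way, a directed path from $b$ to $a$ in $G_\sigma[X^\downarrow]$ uses exactly one cross edge $f$, which falls and satisfies $e\sqsubseteq f$. Maximality gives $f=e$, so $e$ is essential in $G_\sigma[X^\downarrow]$.

The frontier edges separated at the node thus cost at most $C(X^\uparrow)+C(X^\downarrow)$. Over the nodes of one level, all the sets $X^\uparrow$ and $X^\downarrow$ are disjoint. By Lemma~\ref{lem:super}, each level contributes at most $C(U)$.
\end{proof}

\begin{lemma}\label{lem:covering}
Every open edge lies in $\cov_\sigma(f)$ for some open $f\in F_\sigma$.
\end{lemma}
\begin{proof}
Let $e$ be open and rising in $\sigma$. There is a minimal rising edge $f\sqsubseteq e$, and it belongs to $F_\sigma$. If $f$ were settled, then $P$ would say that it rises, because $\sigma$ extends $P$. By Lemma~\ref{lem:dom}, $e$ would then be settled too. So $f$ is open and $e\in\cov_\sigma(f)$. The falling case is symmetric.
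\end{proof}

\subsection{Confirmation Cost Analysis}

\begin{lemma}\label{lem:confirm}
The confirmations of one merge cost at most $L(1+2\ln N)\,C(U)$.
\end{lemma}
\begin{proof}
Consider an iteration with $m$ open edges and prediction $\sigma$. By Lemmas~\ref{lem:frontier} and~\ref{lem:covering}, the covers of the open frontier edges have total size at least $m$, while these edges have total cost at most $L\,C(U)$. So one of them has ratio at least $m/(L\,C(U))$, and so does the edge $f$ that the algorithm chooses. With $g=|\cov_\sigma(f)|$ this means
\[
 c_f\le L\,C(U)\,\frac gm\le L\,C(U)\sum_{j=m-g+1}^{m}\frac1j .
\]
If the comparison is a confirmation, at most $m-g$ edges remain open, by Lemma~\ref{lem:dom}. The number of open edges never increases and is initially at most $N^2$. Hence each term $1/j$ with $j\le N^2$ occurs for at most one confirmation, and these terms sum to at most $1+2\ln N$.
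\end{proof}

\subsection{Mistake Cost Analysis}

\begin{lemma}\label{lem:range}
The potential does not increase when $P$ grows, and it always satisfies
\[
 -\ln(2N+2)\sum_i\tau_i|W_i|\ \le\ \Phi(P)\ \le\ 0 .
\]
\end{lemma}
\begin{proof}
A placement for a larger partial order is also a placement for a smaller one. This gives the first claim. Since $\El_i$ lies in the unit cube, each row of $M_i$ has length at most $1/2$, and $\det M_i\le1$ by Hadamard's inequality. This gives the upper bound.

For the lower bound, let $x_v$ be the rank of $v$ in a linear extension of $P$, divided by $N+1$. Every defining inequality of $Q_i(P)$ has slack at least $1/(N+1)$ at $x$, and its coefficient vector has length at most $\sqrt2$. So we may take $M_i=I/(2N+2)$ for all $i$.
\end{proof}

The next lemma is the geometric step of the inscribed ellipsoid method~\cite{tke}. We need it in a form that specifies the center of the new ellipsoid, and we prove this form in Appendix~\ref{app:omitted}.

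\begin{restatable}[Averaging two ellipsoids]{lemma}{lemavg}\label{lem:avg}
Let a polytope $Q$ contain ellipsoids $\El$ and $\El'$ with centers $x$ and $x'$. Then $Q$ contains an ellipsoid with center $(x+x')/2$ and volume at least $\sqrt{\vol\El\cdot\vol\El'}$. If $x$ is not an interior point of $\El'$, this lower bound on the volume can be multiplied by $\sqrt{9/8}$.
\end{restatable}

\begin{lemma}[Progress from a mistake]\label{lem:drop}
A mistake on an edge of class $j$ lowers the potential by at least $\tau_j/20$.
\end{lemma}
\begin{proof}
Let $P$ and $P'$ be the knowledge before and after the mistake. Let $(x,(\El_i)_i)$ be the placement behind the prediction. Its value is at least $\Phi(P)-\tau_j/20$. Name the endpoints of the edge so that $u$ precedes $v$ in the prediction. Then $x_u\le x_v$, while $v<_{P'}u$. By Lemma~\ref{lem:thin}, $u,v\in W_j$.

Let $(x',(\El_i')_i)$ be any placement for $P'$, with value $\varphi'$. It is also a placement for $P$. The ellipsoid $\El_j'$ lies in the halfspace $y_v\le y_u$, so its interior points satisfy $y_v<y_u$. Hence $x|_{W_j}$ is not an interior point of $\El_j'$.

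For each $i$, apply Lemma~\ref{lem:avg} to $\El_i$ and $\El_i'$ in $Q_i(P)$, using the stronger conclusion for $i=j$. The resulting ellipsoids are centered at the restrictions of the single point $(x+x')/2$, which respects $P$. They therefore form a placement for $P$, and its value shows that
\[
 \Phi(P)\ \ge\ \frac12\Bigl(\Phi(P)-\frac{\tau_j}{20}+\varphi'\Bigr)+\frac{\tau_j}{2}\ln\frac98 .
\]
Since $\ln(9/8)>1/10$, this gives $\varphi'\le\Phi(P)-\tau_j/20$. Now take the supremum over all placements for $P'$.
\end{proof}

\begin{lemma}\label{lem:mistakes}
The mistakes of one merge cost at most $80k\ln(2N+2)\,C(U)$.
\end{lemma}
\begin{proof}
A mistake of class $j$ costs at most $\tau_j$. By Lemma~\ref{lem:drop}, this is at most $20$ times the decrease in potential that it causes. By Lemmas~\ref{lem:range} and~\ref{lem:thin}, the potential never increases and its total decrease is at most $4k\ln(2N+2)\,C(U)$.
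\end{proof}

\subsection{Putting everything together: Proof of Theorem~\ref{thm:main}}

\thmmerge*
\begin{proof}
There are at most $N^2$ cheap edges, so together they cost at most $c_{\max}\le C(U)$. By Lemma~\ref{lem:thin}, thinning all classes costs at most $4kL\,C(U)$. Every other comparison is a confirmation or a mistake, and Lemmas~\ref{lem:confirm} and~\ref{lem:mistakes} bound their cost. Since $k$ and $L$ are $O(\log N)$, each of these amounts is $O(C(U)\log^2N)$.
\end{proof}

\thmmain*
\begin{proof}
Correctness and polynomial running time were shown in Section~\ref{sec:def}. Merges occur at no more than $\lceil\log n\rceil$ depths of the recursion. The sets $U$ at one depth are disjoint, so their values $C(U)$ sum to at most $C(G)$ by Lemma~\ref{lem:super}. By Theorem~\ref{thm:merge}, each depth costs $O(C(G)\log^2n)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{att} M.~Aigner, E.~Triesch, and Zs.~Tuza. Searching for acyclic orientations of graphs. \emph{Discrete Mathematics}, 144:3--10, 1995.

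\bibitem{aks} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi. Sorting in $c\log n$ parallel steps. \emph{Combinatorica}, 3:1--19, 1983.

\bibitem{amm} N.~Alon, S.~Moran, and S.~Moran. Sorting from counterexamples. arXiv:2608.21579, 2026.

\bibitem{at} N.~Alon and Zs.~Tuza. The acyclic orientation game on random graphs. \emph{Random Structures \& Algorithms}, 6:261--268, 1995.

\bibitem{br} I.~Banerjee and D.~Richards. Sorting under forbidden comparisons. In \emph{SWAT}, pages 22:1--22:13, 2016.

\bibitem{bf} S.~Behnezhad and S.~Ferrante. Generalized sorting via four-cycles. arXiv:2611.06745, 2026.

\bibitem{cfgkrs} M.~Charikar, R.~Fagin, V.~Guruswami, J.~Kleinberg, P.~Raghavan, and A.~Sahai. Query strategies for priced information. \emph{Journal of Computer and System Sciences}, 64(4):785--819, 2002.

\bibitem{chvatal} V.~Chv\'atal. A greedy heuristic for the set-covering problem. \emph{Mathematics of Operations Research}, 4(3):233--235, 1979.

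\bibitem{cs} K.~L. Clarkson and P.~W. Shor. Applications of random sampling in computational geometry, II. \emph{Discrete \& Computational Geometry}, 4:387--421, 1989.

\bibitem{dm} M.~Daliri and L.~Mackey. Optimal generalized sorting. arXiv:2612.06291, 2026.

\bibitem{dkmrv} C.~Daskalakis, R.~M. Karp, E.~Mossel, S.~J. Riesenfeld, and E.~Verbin. Sorting and selection in posets. \emph{SIAM Journal on Computing}, 40(3):597--622, 2011.

\bibitem{gj-bi} M.~Goswami and R.~Jacob. An algorithm for bichromatic sorting with polylog competitive ratio. In \emph{ITCS}, 2024. arXiv:2311.05773.

\bibitem{gj-dag} M.~Goswami and R.~Jacob. On instance-optimal algorithms for a generalization of nuts and bolts and generalized sorting. In \emph{APPROX}, 2024. arXiv:2211.04601.

\bibitem{gls} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

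\bibitem{gk} A.~Gupta and A.~Kumar. Sorting and selection with structured costs. In \emph{FOCS}, pages 416--425, 2001.

\bibitem{hhrtt} B.~Haeupler, R.~Hlad\'ik, V.~Rozho\v{n}, R.~E. Tarjan, and J.~T\v{e}tek. Universal optimality of Dijkstra via beyond-worst-case heaps. In \emph{FOCS}, 2024.

\bibitem{hkk} Z.~Huang, S.~Kannan, and S.~Khanna. Algorithms for the generalized sorting problem. In \emph{FOCS}, pages 738--747, 2011.

\bibitem{kl} J.~Kahn and N.~Linial. Balancing extensions via Brunn--Minkowski. \emph{Combinatorica}, 11:363--368, 1991.

\bibitem{kps} Khanna, Putterman, and Song. Preprint on generalized sorting, 2026. Result as reported in~\cite{dm}.

\bibitem{lrsz} P.~Lu, X.~Ren, E.~Sun, and Y.~Zhang. Generalized sorting with predictions. In \emph{SOSA}, 2021. arXiv:2011.00172.

\bibitem{manas} A.~Manas. Sorting with constraints. arXiv:2509.02616, 2025.

\bibitem{pik} O.~Pikhurko. Finding an unknown acyclic orientation of a given graph. \emph{Combinatorics, Probability and Computing}, 19:121--131, 2010.

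\bibitem{reischuk} R.~Reischuk. Probabilistic parallel algorithms for sorting and selection. \emph{SIAM Journal on Computing}, 14(2):396--409, 1985.

\bibitem{tke} S.~P. Tarasov, L.~G. Khachiyan, and I.~I. Erlikh. The method of inscribed ellipsoids. \emph{Soviet Mathematics Doklady}, 37:226--230, 1988.

\bibitem{zuck} D.~Zuckerman. Linear degree extractors and the inapproximability of max clique and chromatic number. \emph{Theory of Computing}, 3:103--128, 2007.

\end{thebibliography}

\appendix
\bigskip
\noindent\textbf{\Large Appendices}

\section{A randomized variation}\label{app:rand}

The algorithm is Quicksort with pivots taken in batches, as in Reischuk's parallel sorting algorithm~\cite{reischuk}. A pivot is compared with those of its neighbors in $G$ whose relation to it is not yet implied.

\thmrand*
\begin{proof}
The piles are disjoint, so $S_\prec\le C(G)$ by Lemma~\ref{lem:super}.

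Let $e=uv$ be an edge with $u\prec v$. Select each key other than $u$ and $v$ independently with probability $p$. Let $g_e(p)$ be the probability that $G_\prec$ has no directed path of length at least two from $u$ to $v$ whose inner keys are all selected. When the keys are dealt into $t$ piles, $u$ and $v$ land in the same pile with probability $1/t$. Given this, $e$ is essential in that pile with probability $g_e(1/t)$. Hence
\begin{equation}\label{eq:piles}
 \sum_{e\in E}c_e\,g_e(1/t)=t\,S_\prec(t)\le t\,S_\prec\qquad(1\le t\le n).
\end{equation}

Put $t_j=\lceil n^{1-j/r}\rceil$ for $1\le j\le r$. Give every key $v$ an independent uniform number $\rho_v\in[0,1]$, and let $V_j=\{v:\rho_v\le1/t_j\}$. In round $j$, compare every edge that has an endpoint in $V_j$ and whose direction does not follow from the earlier rounds. After round $j$ all edges that meet $V_j$ are settled. Since $V_r=V$, the algorithm is correct.

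Consider a round $j\ge2$. Every arc of a path of length at least two with all inner keys in $V_{j-1}$ meets $V_{j-1}$, and is therefore already settled. So $e=uv$ is compared in round $j$ only if it meets $V_j$ and there is no such path from $u$ to $v$. The first event has probability at most $2/t_j$ and depends only on $\rho_u$ and $\rho_v$. The second has probability $g_e(1/t_{j-1})$ and depends only on the other keys. By~\eqref{eq:piles}, the expected cost of the round is at most
\[
 2\,\frac{t_{j-1}}{t_j}\,S_\prec\le4n^{1/r}S_\prec .
\]

For round $1$, note that $g_e(1/n)\ge(1-1/n)^{n-2}\ge1/3$. So~\eqref{eq:piles} gives $\sum_ec_e\le3nS_\prec$, and the expected cost of the round is at most $(2/t_1)\cdot3nS_\prec\le6n^{1/r}S_\prec$.

Summing over the rounds proves the bound. For $r=\lceil\log n\rceil$ we have $n^{1/r}\le2$.
\end{proof}

\section{Approximating the optimal cost}\label{app:hard}

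\thmhard*
\begin{proof}
Zuckerman~\cite{zuck} proved that, for every $\delta>0$, it is NP-hard to distinguish $h$-vertex graphs $F$ with $\alpha(F)\ge h^{1-\delta}$ from those with $\alpha(F)\le h^{\delta}$. Given $F$, let $G$ consist of two copies of $F$ and all edges between the copies, with unit costs. Then $n=2h$ and $\alpha(G)=\alpha(F)=:\alpha$.

Two copies of a maximum independent set of $F$ induce $K_{\alpha,\alpha}$. If one side precedes the other, all its edges are essential. So $C(G)\ge\alpha^2$ by Lemma~\ref{lem:super}. Conversely, in any order the heads of the essential arcs leaving one key are pairwise non-adjacent, so $C(G)\le n\alpha$. Theorem~\ref{thm:main} now gives
\[
 \alpha^2\le C(G)\le\Rand(G)\le\Det(G)\le\gamma\,n\alpha\log^3n .
\]
(The bound of Manas~\cite{manas} would also do here.) All three quantities are thus at least $h^{2-2\delta}$ in the first case and $O(h^{1+\delta}\log^3h)$ in the second. For $\delta=\varepsilon/4$ and large $h$, the ratio of these bounds exceeds $n^{1-\varepsilon}$.
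\end{proof}

\section{Omitted Proofs}\label{app:omitted}

\lemavg*
\begin{proof}
The statement is invariant under invertible affine maps. We may therefore assume that $\El'=x'+\Ball$ and $\El=x+\Lambda\Ball$, where $\Lambda$ is diagonal with positive entries $\lambda_l$. Then $\sqrt{\vol\El\cdot\vol\El'}=\sqrt{\det\Lambda}\cdot\vol\Ball$. Put $\bar x=(x+x')/2$.

By convexity, $Q$ contains $\bar x+\frac12(I+\Lambda)\Ball$. The volume of this ellipsoid is $\sqrt{\det\Lambda}\cdot\vol\Ball$ times
\[
 \prod_l\frac{1+\lambda_l}{2\sqrt{\lambda_l}} .
\]
Every factor is at least $1$, which proves the first claim. A factor with $\lambda_l\ge2$ is at least $3/(2\sqrt2)=\sqrt{9/8}$, which proves the second claim if there is such an entry.

Suppose now that all $\lambda_l<2$ and that $x$ is not an interior point of $\El'$. Then $z=x-x'$ has $\|z\|\ge1$. Let $M=(\Lambda+zz^{\top}/4)^{1/2}$. We have
\[
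 (\det M)^2=\det\Lambda\cdot\Bigl(1+\frac{z^\top\Lambda^{-1}z}{4}\Bigr)\ge\frac98\det\Lambda ,
\]
so it suffices to show that $\bar x+M\Ball\subseteq Q$. Let $p^\top y\le q$ be a defining inequality of $Q$, with slacks $s$ at $x$ and $s'$ at $x'$. Since $Q$ contains both ellipsoids, $s\ge\|\Lambda p\|$ and $s'\ge\|p\|$. Moreover $s'-s=p^\top z$. By the Cauchy--Schwarz inequality, the slack at $\bar x$ satisfies
\[
 \Bigl(\frac{s+s'}2\Bigr)^2=ss'+\frac{(p^\top z)^2}4\ \ge\ p^\top\Lambda p+\frac{(p^\top z)^2}{4}=\|Mp\|^2 .
\]
So the inequality holds on all of $\bar x+M\Ball$.
\end{proof}

\lemcompute*
\begin{proof}
Scale the costs so that $c_{\max}=1$. All weights $\tau_i$ then lie in $[N^{-2},1]$, and the allowed error is at least $1/(20N^2)$. The condition $\El_i\subseteq Q_i(P)$ says that $\|M_ip\|\le q-p^\top x|_{W_i}$ for each of the $O(N^2)$ defining inequalities $p^\top y\le q$ of $Q_i(P)$. These constraints are convex in $(x,M_i)$, and $\ln\det$ is concave on positive definite matrices.

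Introduce variables $t_i$ with $-T\le t_i\le\ln\det M_i$, where $T=\lceil 2kN^3\ln(4N+4)\rceil$, and maximize the linear function $\sum_i\tau_it_i$. The bound $t_i\ge -T$ does not change the optimum. Indeed, by the proof of Lemma~\ref{lem:range}, every term $\tau_i\ln\det M_i$ is nonpositive and some placement has value at least $-kN\ln(2N+2)$. Every placement at least as good has $\ln\det M_i\ge-kN^3\ln(2N+2)$ for all $i$.

The feasible region is a compact convex set in polynomial dimension, contained in a ball of polynomial radius. It contains a ball of inverse polynomial radius around an explicit rational point: take $x$ as in the proof of Lemma~\ref{lem:range}, $M_i=I/(4N+4)$ and $t_i=1-T$. Weak membership can be tested in polynomial time, since only the logarithms need to be approximated.

For a convex body given by a weak membership oracle, together with such inner and outer balls, the ellipsoid method solves the weak linear optimization problem with error $\eta$ in deterministic time polynomial in the input size and $\log(1/\eta)$~\cite[Section~4.3]{gls}. Its output is within distance $\eta$ of the body. Moving the output a $\mathrm{poly}(N)\cdot\eta$ fraction of the way towards the center of the inner ball makes it feasible and changes the objective by at most $\mathrm{poly}(N)\cdot\eta$. A small enough inverse polynomial $\eta$ thus yields a rational placement of the required value. Sorting its coordinates gives the prediction.
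\end{proof}

\end{document}
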